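\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Area and Hausdorff measure of geometrically infinite limit sets]{On the area and the exact Hausdorff measure of limit sets of geometrically infinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of the Ahlfors measure conjecture. If the limit set of a finitely generated, torsion-free, geometrically infinite Kleinian group is not the whole sphere, then its $r$-neighborhood has area at most $(\log\frac1r)^{-\beta+o(1)}$, where $\beta=2^{-|\chi|}$ and $\chi$ is the Euler characteristic of the largest degenerate end. Nothing is assumed about cusps or injectivity radius. The exponent is optimal for closed surface groups of every genus $g$: for each $c\in(4^{1-g},1/2]$ we construct a totally degenerate group whose Patterson--Sullivan measure is proportional to the Hausdorff measure of the gauge function $r^2(\log\frac1r\,\log\log\log\frac1r)^c$. The value $c=1/2$ is the one conjectured by Sullivan ('81) and established by Bishop and Jones ('97) in bounded geometry.
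\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finitely generated Kleinian group\footnote{Here a \emph{Kleinian group} is a discrete group of orientation-preserving isometries of the hyperbolic ball $\B^3$.} whose limit set $\Lambda$ is a proper subset of the sphere $S^2$. One would like to know the exact size of $\Lambda$, meaning a gauge function $\psi$ for which the Hausdorff measure $\HH^\psi$ or the packing measure $\PP^\psi$ of $\Lambda$ is positive and finite, and to identify this measure with the Patterson--Sullivan measure. For geometrically finite groups, Sullivan \cite{Sullivan84} showed that a power of $r$ works unless the Poincar\'e exponent lies strictly between two cusp ranks. Simmons \cite{Simmons} proved that in the remaining case no gauge function works, subject to a mild regularity condition.

If $G$ is geometrically infinite, then $\Lambda$ has dimension two \cite{BJ1} and area zero. The second assertion is the measure conjecture of Ahlfors \cite{Ahlfors}, which follows from the tameness theorem of Agol \cite{Agol} and Calegari--Gabai \cite{CG} by work of Thurston, Bonahon \cite{Bonahon} and Canary \cite{Canary93}. The relevant gauge functions are therefore only slightly larger than $r^2$. Write
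\begin{equation}\label{psic}
\psi_c(r)=r^2\left(\log\frac1r\,\log\log\log\frac1r\right)^c .
\end{equation}
Sullivan \cite{Sullivan81} conjectured that $\psi_{1/2}$ is the correct gauge function for the degenerate groups he was studying. Bishop and Jones \cite{BJ2} proved that $0<\HH^{\psi_{1/2}}(\Lambda)<\infty$ whenever $\B^3/G$ is tame and has injectivity radius bounded below.

This leaves open what happens for all other geometrically infinite groups. The proof of the Ahlfors conjecture gives no rate, and one might expect that a sufficiently wild end brings $\Lambda$ arbitrarily close to having positive area. We show that this is not so, and that the topology of the ends determines how close it can come. Let $\Lambda_r$ denote the $r$-neighborhood of $\Lambda$ in $S^2$, and let $|\cdot|$ denote area.

\begin{theorem}\label{theorem1}
Let $G$ be a finitely generated, torsion-free, geometrically infinite Kleinian group with $\Lambda\neq S^2$. Let $n$ be the maximum of $|\chi(S)|$ over the surfaces $S$ of the degenerate ends of $\B^3/G$ (cf.\ \S\ref{subsectionends}), and let $\beta=2^{-n}$. Then for all small $r$,
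\begin{equation}\label{area}
|\Lambda_r|\lesssim\frac{(\log\log\frac1r)^{1-\beta}}{(\log\frac1r)^{\beta}}\cdot
\end{equation}
In particular, $\HH^{\psi_c}(\Lambda)=\PP^{\psi_c}(\Lambda)=0$ for every $c<\beta$.
\end{theorem}

Our second theorem shows that the whole range between this bound and Sullivan's exponent is filled by exact gauge functions. A closed surface group without parabolics is called \emph{totally degenerate} if exactly one of its two ends is degenerate.

\begin{theorem}\label{theorem2}
Let $g\geq2$ and $4^{1-g}<c\leq1/2$. There is a totally degenerate Kleinian group without parabolics, isomorphic to the fundamental group of the closed surface of genus $g$, such that
\[
0<\HH^{\psi_c}(\Lambda)<\infty .
\]
This group has a unique Patterson--Sullivan measure, which is proportional to $\HH^{\psi_c}|_\Lambda$.
\end{theorem}

For these groups $\beta=4^{1-g}$. Thus the exponent $\beta$ in Theorem \ref{theorem1} cannot be increased for any even $n$, and no positive exponent works for all groups at once.

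\begin{example}
Consider totally degenerate groups of genus two. If $c<1/4$, all of their limit sets are null for $\psi_c$. If $1/4<c\leq1/2$, one of them has $\psi_c$ as an exact gauge function. When $c<1/2$ this limit set has infinite measure for Sullivan's gauge function, so the theorem of Bishop and Jones fails without its hypothesis on the injectivity radius, even in the absence of cusps.
\end{example}

\begin{remark}
The closest earlier work that we know of concerns closed manifolds. Baik, Gekhtman and Hamenst\"adt \cite{BGH} proved an essentially sharp upper bound for the first eigenvalue of a hyperbolic mapping torus in terms of its volume, and the number $2^{2g-2}$ appears in their exponent. (They report that a version was found independently by Lenzhen and Souto.) The combs in our examples, with the length squared at each level, are adapted from their ``arrays of circles''. The loss of a logarithm in the thin part also occurs there and in \cite{Hamenstadt}. Their upper bound uses Minsky's model manifold. Ours rests on an inequality for sweepouts of graphs, Lemma \ref{lemmagraph}, which allows the sweepout to backtrack and therefore needs no model. The idea of reading the density of a conformal measure from the growth of a harmonic function along Brownian paths is Sullivan's \cite{Sullivan81}.
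\end{remark}

\begin{corollary}
For every finitely generated Kleinian group with $\Lambda\neq S^2$ there is $c>0$ such that $|\Lambda_r|\lesssim(\log\frac1r)^{-c}$. If the group is torsion-free and has $m$ generators, then any $c<4^{1-m}$ will do.
\end{corollary}
\begin{proof}
By Selberg's lemma we may assume that the group is torsion-free. If it is geometrically finite, then $\Lambda$ has box dimension less than two \cite{Sullivan84,SU}, which is stronger. Otherwise Theorem \ref{theorem1} applies. A compact core has Euler characteristic at least $1-m$, so its boundary has Euler characteristic at least $2-2m$, and hence $n\leq2m-2$.
\end{proof}

We do not determine whether the factor $(\log\log\frac1r)^{1-\beta}$ in \eqref{area} is needed, nor whether $\beta$ is optimal for odd $n$. It would also be interesting to characterize the geometrically infinite groups that admit an exact gauge function.

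{\bf Convention.} We write $A\lesssim B$ if $A$ is at most a constant multiple of $B$, and $A\asymp B$ if also $B\lesssim A$. Constants may depend on the group and on other objects fixed once and for all, but not on scales, times or indices.

\section{Preliminaries}
We recall a density theorem, the structure of degenerate ends, and some potential theory. From now on $G$ is finitely generated, torsion-free and geometrically infinite, $\Lambda\neq S^2$, and $M=\B^3/G$. We denote the convex core by $\CC$, and we assume that the origin projects to a point $o\in\CC$. For $\xi\in S^2$, the point at distance $s$ from the origin on the ray to $\xi$ is denoted $\xi_s$. Functions on $M$ are identified with their lifts.

\subsection{The Rogers--Taylor density theorem}
Hausdorff and packing measures are defined as in \cite[\S2.1]{Simmons}. For a finite Borel measure $\mu$ on $S^2$ put $\overline D{}^\psi_\mu(\eta)=\limsup_{r\to0}\mu(B(\eta,r))/\psi(r)$.

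\begin{theorem}[{\cite{RT}}]\label{theoremRT}
Let $\psi$ be a doubling gauge function, let $A\subset S^2$ be Borel, and let $t>0$. If $\overline D{}^\psi_\mu\leq t$ on $A$, then $\mu(A)\lesssim t\,\HH^\psi(A)$. If $\overline D{}^\psi_\mu\geq t$ on $A$, then $t\,\HH^\psi(A)\lesssim\mu(A)$.
\end{theorem}

\subsection{Degenerate ends}\label{subsectionends}
Fix a small Margulis constant, and let $M^0$ be $M$ with its cusps removed. By \cite{Agol,CG,Bonahon,Canary93}, $M^0$ has finitely many ends. Each has a neighborhood $E\cong\overline S\times[0,\infty)$, with $\overline S$ a compact surface, which is either disjoint from $\CC$ or contained in $\CC$. In the second case the end is \emph{degenerate}, and we call the interior $S$ of $\overline S$ its surface.

Let $E$ be degenerate. Each component of $\partial\overline S\times[0,\infty)$ lies on the boundary of a rank one cusp. In upper half-space coordinates the cusp is $\{(x,z,y):y\geq1\}$ modulo a translation in $z$, and we may arrange that the component is $\{x\geq0,\ y=1\}$. Let $U_E$ be the union of $E$ and the \emph{half-cusps} $\{x\geq0,\ y\geq1\}$. Then $U_E\subset\CC$ by convexity, and $\partial U_E$ is a properly embedded separating copy of $S$. The set $\CC\setminus\bigcup_EU_E$ has finite volume, since it lies in the union of a compact set, the rank two cusps, and slabs $\{|x|\leq\mathrm{const}\}$ in the rank one cusps.

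Let $\widehat E$ be the union of $E$ and the cusps which it meets. By van Kampen's theorem, $\partial U_E$ is $\pi_1$-injective in $\widehat E$. Proper maps and homotopies of $S$ are always required to send a neighborhood of the punctures into the cusps.

\begin{theorem}[Canary's interpolation of surfaces, {\cite{Canary96}}]\label{theoremcanary}
For a degenerate end with neighborhood $E$ there is a compact set $K\subset M^0$ with the following property. For every smaller neighborhood $E'$ of the end there is a proper homotopy $H_t:S\to\widehat E$, $0\leq t\leq1$, such that
\begin{itemize}
\item[(i)] each $H_t$ is $1$-Lipschitz for some complete hyperbolic metric of finite area on $S$, and is properly homotopic in $\widehat E$ to $\partial U_E$;
\item[(ii)] $H_0(S)\cap M^0\subset K$ and $H_1(S)\cap M^0\subset E'$.
\end{itemize}
\end{theorem}

These are the homotopies constructed in the proof of the Filling Theorem of \cite{Canary96}, whose statement records only that the surfaces fill a neighborhood of the end. One starts with a simplicial hyperbolic surface far out in $E$, interpolates towards a fixed one, and stops if the surface reaches $\overline S\times\{0\}$. The bounded diameter lemma then provides $K$. By Ahlfors' lemma, each singular metric may be replaced by the hyperbolic metric in its conformal class; see \cite{Brock} and \cite[Theorem 2.1]{APT} for this formulation in the case of surface groups.

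\subsection{Potential theory}\label{subsectionpotential}
Define
\[
\rho=\dist(\cdot,\CC),\qquad\Phi=\sech^2\rho,\qquad q=-\Delta\Phi .
\]
Nearest point retraction onto a convex set is $1$-Lipschitz, so $\Phi$ is of class $C^{1,1}$. Almost everywhere off $\CC$ we have $2\tanh\rho\leq\Delta\rho\leq2\coth\rho$ and
\[
q=(2\sech^2\rho-4\tanh^2\rho+2\tanh\rho\;\Delta\rho)\,\Phi .
\]
Hence, almost everywhere,
\begin{equation}\label{q}
2\Phi^2\leq q\leq6\Phi^2\ \text{ off }\CC,\qquad q=0\ \text{ on }\CC .
\end{equation}
The surface $\{\rho=1\}$ has finite area by Ahlfors' finiteness theorem, so
\begin{equation}\label{funnel}
\vol\{0<\rho\leq s\}\lesssim e^{2s},\qquad\int_{M\setminus\CC}\Phi^2<\infty .
\end{equation}
Thus $\Phi\nabla\Phi$ and its divergence are integrable, and Gaffney's version of Stokes' theorem \cite{Gaffney} gives
\begin{equation}\label{stokes}
\int_Mq\Phi=\int_M|\nabla\Phi|^2<\infty .
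\end{equation}

Let $X_t$ be Brownian motion with generator $\Delta$, with law $\Prob_x$ when started at $x$. In $\B^3$ it converges almost surely to a point $\xi\in S^2$. Moreover $\dist(0,X_t)\sim2t$, and $X_t$ lies at distance $O(\log t)$ from the ray to $\xi$; see \cite{Ancona}. Let $\Prob^\xi$ be the law of the motion from the origin conditioned to converge to $\xi$. By rotational symmetry,
\begin{equation}\label{tracking}
\Prob^\xi\big(\text{for all $t\geq t_0$ there is $s\in[t,3t]$ with $\dist(X_t,\xi_s)\leq\log^2t$}\big)\to1
\end{equation}
as $t_0\to\infty$, uniformly in $\xi$.

The Poincar\'e exponent of $G$ is two \cite{BJ1}. A \emph{Patterson--Sullivan measure} is a probability measure $\mu$ on $\Lambda$ such that $\mu(\gamma A)=\int_A|\gamma'|^2\,d\mu$ for all $\gamma\in G$; such measures exist \cite{Sullivan79}. The function
\[
h(x)=\int\left(\frac{1-\|x\|^2}{\|x-\xi\|^2}\right)^2d\mu(\xi)
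\]
is harmonic and $G$-invariant. Let $\Prob^h_x$ be the law of the Doob transform of Brownian motion by $h$. Up to a finite stopping time $\sigma$ it has density $h(X_\sigma)/h(x)$ with respect to $\Prob_x$, and $\Prob^h_o=\int\Prob^\xi\,d\mu(\xi)$.

\section{Proof of Theorem \ref{theorem1}}
We first bound $|\Lambda_r|$ by the energy of a cutoff function on $\CC$. We then construct a cutoff function on a graph that models the thick part of an end, and finally extend it to the thin part.

\begin{lemma}\label{lemmaenergy}
Let $0<\lambda\leq1/2$ and $r=e^{-1/\lambda}$. If $F:M\to[0,1]$ is locally Lipschitz and equal to $1$ off $\CC$, then
\[
|\Lambda_r|\lesssim\lambda+\int_\CC\big(|\nabla F|^2+\lambda F^2\big).
\]
\end{lemma}
\begin{proof}
We may assume that the right side is finite. Let $u=(\lambda-\Delta)^{-1}q\in H^1(M)$. On $\B^3$ the resolvent has kernel $\Gamma_\lambda=e^{-\sqrt{1+\lambda}\,d}/(4\pi\sinh d)$, where $d$ is the distance, and $\lambda-\Delta$ is injective on bounded functions. Since $(\lambda-\Delta)(\Phi-u)=\lambda\Phi$, we get
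\[
(\Phi-u)(x)=\lambda\int_{\B^3}\Gamma_\lambda(x,y)\Phi(y)\,dy\geq0 .
\]
If $\xi\in\Lambda_r$ and $1\leq s\leq1/\lambda$, then $\xi_s$ is within a bounded distance of the convex hull of $\Lambda$, so $\Phi(\xi_s)\gtrsim1$. For these $s$, and for $x$ in a fixed ball outside the hull, $\Gamma_\lambda(x,\xi_s)\gtrsim e^{-2s}$. Integration in polar coordinates gives $\Phi-u\gtrsim|\Lambda_r|$ on that ball. By \eqref{q},
\[
|\Lambda_r|\lesssim\int_Mq\,(\Phi-u).
\]
For every $\varphi\in H^1(M)$ we have $\int qu\geq2\int q\varphi-\int(|\nabla\varphi|^2+\lambda\varphi^2)$. Take $\varphi=\Phi F$. Then $q\varphi=q\Phi$ and $|\nabla\varphi|^2=|\nabla\Phi|^2+|\nabla F|^2$ almost everywhere, so \eqref{stokes} yields
\[
\int_Mq\,(\Phi-u)\leq\int_\CC\big(|\nabla F|^2+\lambda F^2\big)+\lambda\int_{M\setminus\CC}\Phi^2 .
\]
The last integral is finite by \eqref{funnel}.
\end{proof}

Consider a graph whose vertex set $V$ is a finite metric space. Fix $D$ and $N$, and assume that closed balls of radius $D$ have at most $N$ points. A \emph{$k$-sweepout} is a sequence $W_0,\dots,W_\ell$ of subsets of $V$ such that
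\begin{itemize}
\item consecutive sets differ by at most $N$ points, and
\item for each $i$ there are $k$ sets of diameter at most $D$, called \emph{clusters}, such that every edge with exactly one endpoint in $W_i$ has both endpoints in a single cluster.
\end{itemize}
The sets $W_i$ need not be nested. For a function $f$ on $V$, we write $df$ for its increments along the edges, which are oriented arbitrarily.

\begin{lemma}\label{lemmagraph}
There are constants $C_k=C_k(N)$ with the following property. For every $k$-sweepout, every $A\subset V$ and every $0<\lambda\leq1$, there is $f:V\to[0,1]$ with $f=1$ on $A$ and
\[
\sum(df)^2+\lambda\sum_{W_\ell\setminus W_0}f^2\leq C_k\,\#(A)\,\lambda^{2^{-k}} .
\]
\end{lemma}
\begin{proof}
We use induction on $k\geq0$. Let $Z=W_\ell\setminus W_0$ and $Q(f,f')=\sum df\,df'+\lambda\sum_Zff'$. The value of the quadratic form $Q$ at a maximum of functions is at most the sum of its values at those functions. So we may assume that $A=\{v\}$.

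Let $u$ minimize $Q(u,u)$ subject to $u(v)=1$, and let $\kappa$ be the minimum. By truncation we may take $0\leq u\leq1$. Minimality gives
\begin{equation}\label{EL}
Q(u,f)=\kappa f(v)\quad\text{for all }f.
\end{equation}
Put $m(W)=\lambda\sum_{W\cap Z}u$. Taking $f=1$ shows that $m(W_\ell)=\kappa$, while $m(W_0)=0$.

If $\kappa\leq8N\lambda$ we are done. Otherwise $m(W_i)$ moves in steps smaller than $\kappa/8$. Let $i_1$ be the first index with $m(W_{i_1})\geq5\kappa/8$, and let $i_0$ be the last earlier index with $m(W_{i_0})\leq3\kappa/8$. With $Z'=W_{i_1}\setminus W_{i_0}$, we have
\[
m(Z')\geq\kappa/4,\qquad\kappa/4\leq m(W_i)\leq3\kappa/4\quad(i_0\leq i\leq i_1).
\]
For these $i$, applying \eqref{EL} to the indicator function of $W_i$ gives
\[
\Big|\sum du\,d\mathbf 1_{W_i}\Big|=|\kappa\mathbf 1_{W_i}(v)-m(W_i)|\geq\kappa/4 .
\]
The sum has at most $kN^2$ nonzero terms. This is impossible if $k=0$, which settles that case. If $k\geq1$, call an edge \emph{heavy} if $|du|\geq\kappa/(4kN^2)$ on it. We have shown that for $i_0\leq i\leq i_1$, some cluster of $W_i$ contains a heavy edge.

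Since $\sum(du)^2\leq\kappa$, there are at most $16k^2N^4/\kappa$ heavy edges. Let $A'$ consist of $v$ and all points within distance $D$ of an endpoint of a heavy edge. As there is at least one heavy edge, $\#(A')\leq48k^2N^5/\kappa$. Delete all edges with both endpoints in $A'$. In the new graph, $W_{i_0},\dots,W_{i_1}$ is a $(k-1)$-sweepout, because each of these sets has a cluster contained in $A'$. By induction there is $f:V\to[0,1]$ with $f=1$ on $A'$ and
\[
\kappa':=\sum(df)^2+\lambda\sum_{Z'}f^2\leq48k^2N^5C_{k-1}\,\frac{\lambda^{2^{1-k}}}{\kappa}\cdot
\]
The first sum may be taken over the original graph, since $df=0$ on the deleted edges. By \eqref{EL},
\[
\sum du\,df=\lambda\sum_Zu(1-f)\geq m(Z')-\lambda\sum_{Z\cap Z'}uf .
\]
The Cauchy--Schwarz inequality now gives $\kappa/4\leq m(Z')\leq\sqrt{\kappa\kappa'}$. Thus $\kappa\leq16\kappa'$, and so $\kappa^2\leq768k^2N^5C_{k-1}\lambda^{2^{1-k}}$. This completes the induction.
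\end{proof}

Fix a degenerate end with neighborhood $E$ and surface $S$. Let $E^{\mathrm{th}}$ be $E$ with all open Margulis tubes of radius greater than $3$ removed. The injectivity radius of $M$ is bounded below on $E^{\mathrm{th}}$. Let $V_E$ be a maximal $1$-separated subset of $E^{\mathrm{th}}$, and join two of its points by an edge when their distance in $M$ is at most $4$. By volume comparison in $\B^3$, the number of points of $V_E$ in a ball is bounded in terms of the radius.

\begin{lemma}\label{lemmaend}
Fix a finite set $A\subset V_E$. For each $0<\lambda\leq1$ there is $f:V_E\to[0,1]$ with $f=1$ on $A$ and $\sum(df)^2+\lambda\sum f^2\lesssim\lambda^\beta$.
\end{lemma}
\begin{proof}
There is $\epsilon>0$ such that every loop in $\widehat E$ of length less than $\epsilon$ that comes within distance $4$ of $V_E$ is null-homotopic in $\widehat E$. Away from $\partial\widehat E$ this is the bound on the injectivity radius, and only a bounded part of $\partial\widehat E$ comes within distance $5$ of $V_E$.

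Let $H_t$ be as in Theorem \ref{theoremcanary}. It is $\pi_1$-injective into $\widehat E$, so every point of $S$ that it sends within distance $4$ of $V_E$ lies on no essential loop shorter than $\epsilon$. We may assume $\epsilon$ is below the two-dimensional Margulis constant. The set of such thick points of a hyperbolic surface has at most $|\chi(S)|\leq n$ components, each of bounded diameter. Therefore:
\begin{equation}\label{clusters}
\begin{split}
&\text{the part of $H_t(S)$ within distance $4$ of $V_E$ is covered by}\\
&\text{$n$ sets whose diameters are bounded independently of $t$ and $E'$.}
\end{split}
\end{equation}

Fix a point $x_0\in M^0\setminus\widehat E$. The map $H_t$ is properly homotopic to a separating surface. So for $x\notin H_t(S)$, the mod $2$ intersection number of $H_t$ with a path from $x_0$ to $x$ does not depend on the path. Call it the \emph{parity} of $x$. It is locally constant in $(x,t)$. Choose a product neighborhood $E''$ of the end, disjoint from $K$. At time $0$ the parity is constant on $E''$. It is odd there, since points far out in $E$ are not met by a proper homotopy from $H_0$ to $\partial U_E$. Enlarge $A$ so that it contains the finite set $V_E\setminus E''$.

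Let $V\subset V_E$ be finite and contain $A$, and take $E'$ to be a product neighborhood disjoint from $V$. Let $W(t)$ be the set of points of $V$ that lie on $H_t(S)$ or have even parity. Then $W(0)\subset A$. Also $W(1)=V$, because $M^0\setminus E'$ is connected.

If an edge has exactly one endpoint in $W(t)$, then a shortest segment between its endpoints meets $H_t(S)$. If $t'$ is close to $t$, then each point of $W(t)\triangle W(t')$ lies on $H_s(S)$ for some $s$ between $t$ and $t'$. By properness and uniform continuity, it then lies within distance $1$ of $H_t(S)$. In view of \eqref{clusters}, a fine partition of $[0,1]$ produces an $n$-sweepout of $V$, with $D$ and $N$ independent of $V$.

Lemma \ref{lemmagraph} gives the required function on $V$, the points of $A$ contributing at most $\lambda\,\#(A)$. Let $V$ increase to $V_E$, pass to a pointwise limit, and apply Fatou's lemma.
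\end{proof}

The extension to the thin part is provided by the next lemma, whose proof is in \S\ref{sectionaux}.

\begin{lemma}\label{lemmathin}
There is a finite set $A\subset V_E$ with the following property. If $f:V_E\to[0,1]$ equals $1$ on $A$ and $L\geq2$, then there is a locally Lipschitz $F:M\to[0,1]$, equal to $1$ off $U_E$, with
\[
\int|\nabla F|^2\lesssim L\sum(df)^2+e^{-L}\Big(1+\sum f^2\Big),\qquad\int_{U_E}F^2\lesssim1+\sum f^2 .
\]
\end{lemma}

Now let $r$ be small, and put $\lambda=1/\log(1/r)$ and $L=\log(1/\lambda)$. Apply Lemma \ref{lemmaend} with $\lambda/L$ in place of $\lambda$, and then Lemma \ref{lemmathin}. We obtain a function $F_E$ with
\[
\int_{U_E}\big(|\nabla F_E|^2+\lambda F_E^2\big)\lesssim\lambda+L\Big(\sum(df)^2+\frac\lambda L\sum f^2\Big)\lesssim L^{1-\beta}\lambda^\beta .
\]
Let $F$ be the product of the $F_E$ over the degenerate ends. The sets $U_E$ may be taken disjoint, and the rest of $\CC$ has finite volume. So Lemma \ref{lemmaenergy} gives \eqref{area}.

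If $c<\beta$, then by \eqref{area} the function $J(\xi)=\psi_c(d)/d^2$, where $d=\dist(\xi,\Lambda)$, is integrable near $\Lambda$, and $|\Lambda|=0$. Disjoint balls $B_j$ centered in $\Lambda$ with diameters at most $r$ satisfy
\[
\sum_j\psi_c(\diam B_j)\lesssim\sum_j\int_{B_j}J\leq\int_{\Lambda_r}J ,
\]
which tends to $0$ with $r$. Hence $\PP^{\psi_c}(\Lambda)=0$, and therefore $\HH^{\psi_c}(\Lambda)=0$. \qed

\section{Proof of Theorem \ref{theorem2}}
Let $n=2g-2$ and write $c=1/(2+a)$, so that $0\leq a<2^n-2$. Put $\psi=\psi_c$ and $\phi(t)=(t\log\log t)^c$, modified to be constant for $t\leq100$. Thus $\psi(e^{-t})=e^{-2t}\phi(t)$ for large $t$. We use an end which is a chain of regions of bounded electrical resistance, the $k$th of which has volume about $k^a$. The average of a function $f$ over a set $B$ is denoted $f_B$.

\begin{lemma}\label{lemmaexample}
There are a totally degenerate group of genus $g$ without parabolics, a number $b<2$, and disjoint closed connected surfaces $\Sigma_1,\Sigma_2,\dots$ in the interior of $\CC$, which separate $M$ and exit the degenerate end in order, with the following properties. Let $R_k$ be the compact region between $\Sigma_k$ and $\Sigma_{k+1}$, and let $M_k$ be the component of $M\setminus\Sigma_k$ containing $M\setminus\CC$.
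\begin{itemize}
\item[(a)] $\CC\cap\overline{M_1}$ is compact, $\diam(\Sigma_k\cup\Sigma_{k+1})\lesssim1$, and $\vol(R_k)\lesssim k^a$.
\item[(b)] There is a Lipschitz function $\tau$ on $M$ with $\tau=1$ on $M_1$, $\tau=k$ on $\Sigma_k$, $k\leq\tau\leq k+1$ on $R_k$, and $\int_{R_k}|\nabla\tau|^2\lesssim1$.
\item[(c)] There are sets $B_k\subset R_k$ of volume $\asymp1$, contained in a bounded neighborhood of $\Sigma_k$, and probability measures $\nu_k$ on $R_k$ of density $\lesssim k^{-a}$, such that for all $f\in H^1_{\mathrm{loc}}$,
\[
|f_{B_k}-f_{B_{k+1}}|^2\lesssim\int_{R_k\cup R_{k+1}}|\nabla f|^2,\qquad\Big|f_{B_k}-\int f\,d\nu_k\Big|^2\lesssim k^b\int_{R_k}|\nabla f|^2 .
\]
\end{itemize}
\end{lemma}

The construction is given in \S\ref{sectionaux}. We take $o\in\Sigma_1$, and let $T_k$ be the hitting time of $\Sigma_k$. By (c) and the Cauchy--Schwarz inequality,
\begin{equation}\label{path}
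|f_{B_i}-f_{B_j}|^2\lesssim|i-j|\int_M|\nabla f|^2 .
\end{equation}
When \eqref{path} is applied to a function on a subdomain, the function is extended by its constant boundary values. We also use Harnack's inequality in the following form. If $v\geq0$ and $|\Delta v|\leq A$ on a neighborhood of $\Sigma_j$ of large fixed radius, then $\sup v\lesssim\inf v+A$ on $\Sigma_j\cup B_j$.

Fix any Patterson--Sullivan measure $\mu$, and let $h$ be its harmonic function.

\begin{lemma}\label{lemmah}
We have $h\asymp\tau$ on $\CC$ and $h\lesssim\Phi$ off $\CC$. Consequently, for every $\eta\in\Lambda$,
\begin{equation}\label{density}
\overline D{}^\psi_\mu(\eta)\asymp\limsup_{s\to\infty}\frac{\tau(\eta_s)}{\phi(s)}\cdot
\end{equation}
\end{lemma}
\begin{proof}
Let $x$ lie outside the convex hull, with nearest point $x'$. The limit set lies beyond the support plane at $x'$, so comparing Poisson kernels gives $h(x)\leq\Phi(x)h(x')$. Since $\partial\CC$ is compact, $h\lesssim\Phi$ off $\CC$.

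For large $k$ let $\omega=\Prob_\bullet(T_k<\infty)$ on $M_k$. This function is harmonic, and $\omega\leq\Phi$ because $\Phi$ is superharmonic. Hence $\omega\in H^1(M_k)$, by \eqref{funnel} and Caccioppoli's inequality. As $\Phi-\omega\in H^1_0(M_k)$ and $\nabla\Phi=0$ near $\Sigma_k$,
\[
\int|\nabla\omega|^2=\int\nabla\Phi\cdot\nabla\omega=\int q\omega\asymp\omega(o).
\]
The last step uses \eqref{q}, Harnack's inequality near $\partial\CC$, and the maximum principle off $\CC$. Comparison with $(\tau-1)/(k-1)$ shows that $\int|\nabla\omega|^2\lesssim1/k$. In particular $\omega_{B_1}\leq1/2$, and then \eqref{path} shows that $\int|\nabla\omega|^2\gtrsim1/k$. Thus $\omega(o)\asymp1/k$.

By Harnack's inequality and the maximum principle, $1=h(o)\asymp h(x)\omega(o)$ for $x\in\Sigma_k$. So $h\asymp k$ on $\Sigma_k$, and hence on $R_k$.

Finally, for integers $s$, splitting the Poisson integral into annuli gives
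\[
h(\eta_s)\asymp e^{-2s}+\sum_{j=0}^se^{-2(s-j)}\,e^{2j}\mu\big(B(\eta,e^{-j})\big).
\]
Since $\phi$ increases to infinity, $\overline D{}^\psi_\mu(\eta)\asymp\limsup h(\eta_s)/\phi(s)$. As $\eta_s$ projects into $\CC$, this is \eqref{density}.
\end{proof}

Let $\Gamma$ be the Green function of $M$. By the maximum principle, $\Gamma(o,\cdot)\lesssim\Phi$ away from $o$. Therefore
\begin{equation}\label{meantime}
\Exp^h_oT_k\leq\int_{M_k}\Gamma(o,\cdot)\,h\lesssim1+\int_{M_k}\tau\Phi^2\lesssim k^{2+a}.
\end{equation}
The same bound holds for $\Exp^h_xT_k$ if $x\in\Sigma_j$, $j\leq k/2$ and $k$ is large. Indeed, the function $v=\Exp^h_\bullet T_k$ satisfies $-\Delta(hv)=h$. Harnack's inequality and the strong Markov property give $\sup_{\Sigma_j}v\lesssim\inf_{\Sigma_j}v+1\leq v(o)+1$.

The next lemma says that crossing $l$ regions near $\Sigma_j$ takes time about $l^2j^a$.

\begin{lemma}\label{lemmacrossing}
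There are an integer $K\geq2$ and a number $p\in(0,1)$ such that for all large $l$, all $j>Kl$ and all $x\in\Sigma_j$:
\begin{itemize}
\item[(i)] $\Prob^h_x(T_{j+l}\leq l^2j^a/p)\geq p$;
\item[(ii)] if $l\geq j/\log j$, then $\Prob^h_x(T_{j+l}\geq p\,l^2j^a)\geq p$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\Omega$ be the region between $\Sigma_{j-Kl}$ and $\Sigma_{j+l}$, and let $\sigma$ be the exit time from $\Omega$. Let $\omega$ be the probability of exiting through $\Sigma_{j-Kl}$. Comparison with an affine function of $\tau$ gives $\int|\nabla\omega|^2\lesssim1/(Kl)$. So $\omega_{B_j}^2\lesssim1/K$ by \eqref{path}, with constants independent of $K$. Fix $K$ so large that $\omega\leq1/4$ on $\Sigma_j$.

Let $\gamma\in H^1_0(\Omega)$ solve $-\Delta\gamma=\mathbf 1_{B_j}/\vol(B_j)$. Then $\gamma_{B_j}=\int|\nabla\gamma|^2$, so \eqref{path} gives $\gamma_{B_j}\lesssim l$. By Harnack's inequality and the maximum principle, $\gamma\lesssim l$ everywhere. The average of $\Exp_\bullet\sigma$ over $B_j$ equals $\int\gamma\lesssim l^2j^a$, and Harnack's inequality gives the same bound on $\Sigma_j$. By Markov's inequality, with $\Prob_x$-probability at least $1/2$ the motion exits through $\Sigma_{j+l}$ in time $O(l^2j^a)$. On this event $h(X_\sigma)\asymp h(x)$, which proves (i).

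(ii) Now let $\Omega$ be the region between $\Sigma_{j-l}$ and $\Sigma_{j+l}$, with exit time $\sigma$. Put $\lambda=1/(l^2j^a)$ and $\mathcal E(f)=\int(|\nabla f|^2+\lambda f^2)$. Let $\gamma\in H^1_0(\Omega)$ solve $(\lambda-\Delta)\gamma=\mathbf 1_{B_j}/\vol(B_j)$. As before, $\gamma\geq0$ and $\gamma_{B_j}=\mathcal E(\gamma)\lesssim l$. The function $\varphi=(l-|\tau-j|)_+$ has $\varphi_{B_j}\geq l-1$ and $\mathcal E(\varphi)\lesssim l$. So by the Cauchy--Schwarz inequality,
\[
\gamma_{B_j}\geq\varphi_{B_j}^2/\mathcal E(\varphi)\gtrsim l .
\]
By \eqref{path} there is a constant $\epsilon\in(0,1)$ such that $\gamma_{B_i}\gtrsim l$ for $j\leq i\leq j+\epsilon l$. Summing over these $i$ and using (c),
\[
\sum_i\Big|\gamma_{B_i}-\int\gamma\,d\nu_i\Big|\lesssim j^{b/2}\,l^{1/2}\,\mathcal E(\gamma)^{1/2}\lesssim j^{b/2}\,l=o(l^2).
\]
This is where $b<2$ is needed. It follows that $\int\gamma\gtrsim j^a\sum_i\int\gamma\,d\nu_i\gtrsim j^al^2$.

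The function $v=\Exp_\bullet(1-e^{-\lambda\sigma})$ solves $(\lambda-\Delta)v=\lambda$, so $v_{B_j}=\lambda\int\gamma\gtrsim1$. Since $|\Delta v|\leq\lambda$ is small, Harnack's inequality gives $v(x)\gtrsim1$. Now $\Prob_x(\lambda\sigma\geq t)\geq v(x)-t$ for all $t>0$. Also $T_{j+l}\geq\sigma$ and $h(X_\sigma)\asymp h(x)$. This proves (ii).
\end{proof}

We deduce the two halves of a law of the iterated logarithm. Put $\theta(k)=k^{2+a}/\log\log k$, and note that $\phi(\theta(k))\asymp k$.

\begin{lemma}\label{lemmaLIL}\leavevmode
\begin{itemize}
\item[(i)] $\Prob^h_o$-almost surely, $\limsup_{t\to\infty}\tau(X_t)/\phi(t)$ is at most a fixed constant.
\item[(ii)] Let $k_i=2^{i^2}$. There is $\epsilon_0>0$ such that for large $I$ the event
\[
\mathcal A_I=\{k_i<\epsilon_0\,\phi(T_{k_i})\text{ for all }I/2\leq i\leq I\}
\]
satisfies $\Prob^h_o(\mathcal A_I)\leq e^{-\sqrt I/3}$.
\end{itemize}
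\end{lemma}
\begin{proof}
(i) Let $k=2^i$, $m=\lceil(16/p)\log i\rceil$ and $l=\lfloor k/m\rfloor$. To pass from $\Sigma_k$ to $\Sigma_{2k}$, the motion makes $m$ successive crossings of length $l$. By Lemma \ref{lemmacrossing}(ii), the number of these that take time at least $p\,l^2k^a$ dominates a binomial variable with parameters $m$ and $p$. It is thus at least $pm/2$, except with probability $e^{-pm/8}\leq i^{-2}$. By the Borel--Cantelli lemma, $T_{2k}\gtrsim ml^2k^a\asymp\theta(k)$ for all large $i$. This implies (i).

(ii) Let $k=k_i$, $m=\lfloor\log i/(3\log(1/p))\rfloor$ and $l=\lceil k/m\rceil$. Let $j$ be the integer in $(Kl,(K+1)l]$ congruent to $k$ modulo $l$. For large $i$ we have $2k_{i-1}\leq j\leq k$. From any point of $\Sigma_{k_{i-1}}$, the motion reaches $\Sigma_j$ in time $O(l^{2+a})$ with probability at least $1/2$, by \eqref{meantime} and the remark after it. It then reaches $\Sigma_k$ after at most $m$ crossings of length $l$, to which Lemma \ref{lemmacrossing}(i) applies. So, conditionally on the path up to time $T_{k_{i-1}}$, we have
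\begin{equation}\label{fast}
T_{k_i}-T_{k_{i-1}}\lesssim ml^2k^a\asymp\theta(k_i)
\end{equation}
with probability at least $p^m/2\geq i^{-1/2}$. The probability that \eqref{fast} fails for all $i\in[I/2,I]$ is therefore at most $e^{-\sqrt I/2}$.

By \eqref{meantime}, $\Prob^h_o(T_{k_{i-1}}>\theta(k_i))\lesssim4^{-i}$. Outside an event of probability $e^{-\sqrt I/2}+O(2^{-I})$, then, some $i\in[I/2,I]$ has $T_{k_i}\lesssim\theta(k_i)$, and hence $\phi(T_{k_i})\lesssim k_i$.
\end{proof}

Since $\tau$ is Lipschitz, Lemma \ref{lemmaLIL}(i) and the tracking of rays by Brownian motion (\S\ref{subsectionpotential}) show that the right side of \eqref{density} is bounded by a constant for $\mu$-almost every $\eta$. By Theorem \ref{theoremRT},
\begin{equation}\label{lower}
\mu\lesssim\HH^\psi|_\Lambda .
\end{equation}
For the reverse inequality we must control all points of small density, including those that $\mu$ does not see.

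\begin{lemma}\label{lemmanull}
For each $s_0$, the set $A=\{\eta\in\Lambda:\tau(\eta_s)\leq\frac14\epsilon_0\phi(s)\text{ for all }s\geq s_0\}$ has $\HH^\psi(A)=0$.
\end{lemma}
\begin{proof}
Let $I$ be large, and put $k=k_I$, $T=(k\log k)^{2+a}$ and $r=e^{-3T}$. Let $A_r$ be the $r$-neighborhood of $A$. Let $\mathcal B$ be the event that $T_{k_i}\geq t_0$ for all $i\geq I/2$, and that
\[
\rho(X_t)\leq2\log^2T\quad\text{and}\quad\tau(X_t)<\epsilon_0\phi(t)\qquad(t_0\leq t\leq T).
\]
If $\xi\in A_r$, then for some $\eta\in A$ the distance from $\xi_s$ to $\eta_s$ is bounded for $s\leq3T$. Also $\phi(3t)\leq2\phi(t)$ for large $t$. So by \eqref{tracking} we can fix $t_0$ such that $\Prob^\xi(\mathcal B)\geq1/2$ for all large $I$ and all $\xi\in A_r$. Averaging over $\xi\in S^2$ gives $|A_r|\lesssim\Prob_o(\mathcal B)$.

If $\mathcal B$ occurs and $T_k\leq T$, then $\mathcal A_I$ occurs. Since $h\asymp k$ on $\Sigma_k$,
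\[
\Prob_o(\mathcal B,\ T_k\leq T)\lesssim k^{-1}\Prob^h_o(\mathcal A_I)\leq k^{-1}e^{-\sqrt I/3}.
\]
If $\mathcal B$ occurs and $T_k>T$, then the motion spends time at least $T/2$ in the set $Y=M_k\cap\{\rho\leq2\log^2T\}$. By Markov's inequality, the bound $\Gamma(o,\cdot)\lesssim\Phi$, and \eqref{funnel},
\[
\Prob_o(\mathcal B,\ T_k>T)\leq\frac2T\int_Y\Gamma(o,\cdot)\lesssim\frac{k^{1+a}+\log^2T}{T}\lesssim\frac1{k\log^2k}\cdot
\]
The set $A$ can be covered by $O(|A_r|/r^2)$ balls of diameter $r$, and $\phi(3T)\lesssim k(\log k)^{3/2}$. The $\psi$-sum of this cover is at most a constant times
\[
\phi(3T)\,|A_r|\lesssim(\log k)^{3/2}e^{-\sqrt I/3}+(\log k)^{-1/2}.
\]
As $\log k\asymp I^2$, this tends to zero.
\end{proof}

By Lemma \ref{lemmanull} and \eqref{density}, $\overline D{}^\psi_\mu\gtrsim1$ on $\Lambda$ outside an $\HH^\psi$-null set. Theorem \ref{theoremRT} and \eqref{lower} now give $\HH^\psi|_\Lambda\asymp\mu$. In particular $0<\HH^\psi(\Lambda)<\infty$.

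Since $\psi(tr)/\psi(r)\to t^2$ as $r\to0$, the measure $\nu=\HH^\psi|_\Lambda$ is $2$-conformal \cite[\S4]{Simmons}. Let $t$ be maximal such that $\mu\geq t\nu$. If $\mu-t\nu$ were nonzero, it would be a multiple of a Patterson--Sullivan measure. It would then be comparable to $\nu$ by what we have just proved, contradicting the choice of $t$. So $\mu=t\nu$, and as $\mu$ was arbitrary, this also proves uniqueness. \qed

\section{Proofs of auxiliary facts}\label{sectionaux}

\begin{proof}[Proof of Lemma \ref{lemmathin}]
On $E^{\mathrm{th}}$ define
\[
u=\frac{\sum_vf(v)\pi_v}{\sum_v\pi_v},\qquad\pi_v=\big(2-\dist(\cdot,v)\big)_+ .
\]
At each point the denominator is at least $1$, boundedly many terms are nonzero, and the corresponding vertices are pairwise adjacent. The boundaries of the tubes and cusps have bounded area in each ball of radius $2$, because they have disjoint collars of width $1$. Hence
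\begin{equation}\label{trace}
\int|\nabla u|^2\lesssim\sum(df)^2,\qquad\int u^2\lesssim\sum f^2,
\end{equation}
both for volume integrals over $E^{\mathrm{th}}$ and for area integrals over the boundaries of the tubes and half-cusps.

Only finitely many tubes meet the compact surface $\overline S\times\{0\}$. Let $A$ consist of all vertices within distance $3$ of this surface or of these tubes. Set $F=u$ on $E^{\mathrm{th}}$, and $F=1$ on these tubes and off $U_E$.

In any other tube or half-cusp, use as coordinates the nearest boundary point and the depth $s$. Let $\|\cdot\|$ be the $L^2$ norm on the boundary. The surface at depth $s$ is uniformly bi-Lipschitz to the boundary scaled by $e^{-s}$, except within distance $1$ of the core of a tube. So for a function $\chi(s)$ vanishing in that region, and a function $w$ on the boundary,
\begin{equation}\label{product}
\int|\nabla(w\chi)|^2\lesssim\int\big(\chi^2\|\nabla w\|^2+e^{-2s}\chi'^2\|w\|^2\big)\,ds .
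\end{equation}
Let $\chi_t$ equal $1$ for $s\leq t$ and $0$ for $s\geq t+1$, and be affine in between.

In a tube of radius $R\geq L+2$, set $F=u\chi_L$. Its energy is $\lesssim L\|\nabla u\|^2+e^{-2L}\|u\|^2$ by \eqref{product}.

In a tube of radius $3<R<L+2$, set $F=\bar u+(u-\bar u)\chi_{R-2}$, where $\bar u$ is the mean of $u$ on the boundary. The boundary is a flat torus of diameter $\lesssim e^R$, so $\|u-\bar u\|^2\lesssim e^{2R}\|\nabla u\|^2$. The energy is thus $\lesssim L\|\nabla u\|^2$.

In a half-cusp, where $y=e^s$, set $F=u\chi_L+(1-\chi_L)(1-x/y)_+$. This equals $1$ on $\{x=0\}$. The second term has bounded gradient and is supported in $\{y\geq e^L,\ x\leq y\}$, a set of volume $\lesssim e^{-L}$. The first term is estimated as for a large tube.

In all cases $\int F^2\lesssim\|u\|^2$, with an additional $O(1)$ for each of the finitely many half-cusps. Summing and using \eqref{trace} completes the proof.
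\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaexample}]
We glue standard blocks along thrice-punctured spheres, as in \cite{Agol03}, and remove the cusps by iterated Dehn filling, as in \cite{BO}. We use Thurston's hyperbolization theorem for acylindrical pared manifolds and his hyperbolic Dehn surgery theorem \cite{Kapovich,Thurston}.

\emph{Blocks.} Let $S$ be the closed surface of genus $g$. Choose a pants decomposition $\Pi$ whose dual graph is a path $P_1,\dots,P_n$ with a loop at each end and every second edge doubled. Let $\alpha_1\in\Pi$ be the curve with $P_1$ on both sides. For $2\leq j\leq n-1$, let $\alpha_j\in\Pi$ be a curve between $P_{j-1}$ and $P_j$.

Our alphabet consists of $\alpha_1,\dots,\alpha_{n-1}$ and one more letter $z$. For the letter $\alpha_j$, let $Y$ be the component of $S\setminus(\Pi\setminus\alpha_j)$ containing $\alpha_j$. For $z$, let $Y=S$. We say that the letter \emph{uses} the pants contained in $Y$. Let $\Pi_Y$ be the set of curves of $\Pi$ inside $Y$. Choose a compactly supported homeomorphism $\vartheta$ of $Y$ such that $\Pi_Y$ and $\vartheta(\Pi_Y)$ share no isotopy class. The \emph{block} of the letter is
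\[
\big(Y\times[0,1]\big)\setminus\big(\Pi_Y\times\{0\}\cup\vartheta(\Pi_Y)\times\{1\}\big),
\]
with its hyperbolic metric of finite volume and totally geodesic boundary. Its bottom, and via $\vartheta$ its top, consist of one thrice-punctured sphere for each pair of pants used.

Also fix a compact hyperbolic manifold $Q$ whose totally geodesic boundary has two components, $S$ and $S'$. One can be obtained by Dehn filling an excellent knot \cite{Myers} in $S\times[0,1]$. Then $Q\setminus\Pi$ also has a metric of finite volume with totally geodesic boundary.

\emph{The word.} Let $b=a/(2^{n-1}-1)$, so that $b<2$. Given $k$, let $L=\lceil k^b\rceil$ and $L_j=L^{2^{n-1-j}}$. Define words
\[
w_0=\emptyset,\qquad w_j=(\alpha_jw_{j-1})^{L_j}\quad(1\leq j\leq n-1),\qquad w^{(k)}=w_{n-1}.
\]
The word $w^{(k)}$ contains $m_j=L_{j+1}\cdots L_{n-1}=L_j/L$ copies of $w_j$. It has $m_0=L^{2^{n-1}-1}\asymp k^a$ letters $\alpha_1$, and at most $nm_0$ letters in all.

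Starting from $Q\setminus\Pi$, stack the blocks of $zw^{(1)}zw^{(2)}\cdots$ in order. The bottom of each block is glued to the currently exposed copies of the pants it uses. The gluings can be made isometric, since thrice-punctured spheres are rigid. The result is homeomorphic to $Q\cup(S\times[0,\infty))$ minus a locally finite link of level curves, each of which is a rank two cusp. Truncate every block by removing the cusp neighborhoods in which the horocycles have length less than a fixed small constant. These neighborhoods match across the gluings, and the truncated blocks have finitely many isometry types.

\emph{Filling.} Call the blocks of $zw^{(k)}$ the $k$th stage. We fill the cusps one stage at a time. Suppose that after $k-1$ steps, the union of $Q\setminus\Pi$ and the first $k-1$ stages has become a hyperbolic manifold of finite volume, with totally geodesic boundary and no rank two cusps. Its top still consists of thrice-punctured spheres, so all later stages can be glued on as before. Call the resulting metric $\mathbf m_{k-1}$.

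Adding the $k$th stage closes up finitely many rank two cusps. Fill them with coefficient $1/m$ relative to the level framing. This changes the gluing by Dehn twists, and so preserves the product structure of $S\times[0,\infty)$. Apply the Dehn surgery theorem and Mostow rigidity to the double of the union of the first $k$ stages and $Q\setminus\Pi$. For large $m$ we obtain a manifold of the same kind, and a metric $\mathbf m_k$ which converges to $\mathbf m_{k-1}$ smoothly on compact sets as $m\to\infty$. We may take $\mathbf m_k=\mathbf m_{k-1}$ beyond stage $k+1$.

Consider the compact set formed by the truncation of $Q\setminus\Pi$, the truncated blocks of the first $k+1$ stages, and the solid tori inserted at earlier steps. Choose $m$ so large that the two metrics are extremely close on this set. We can thus arrange that the $\mathbf m_k$ converge smoothly to a hyperbolic metric on $Q\cup(S\times[0,\infty))$, with $S'$ totally geodesic, which is $2$-bi-Lipschitz to the original metric on every truncated block.

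Let $\Sigma_k$ be the surface $S\times\{1/2\}$ in the $k$th block $z$. These surfaces have disjoint collars of uniformly bounded geometry, and the regions between them are compact. Hence the limit metric is complete and has no cusps. Its end is degenerate, since the $\Sigma_k$ exit it and have bounded diameter.

Attach a Fuchsian funnel along $S'$, and let $M$ be the cover corresponding to $\pi_1(S)$. The end $S\times[0,\infty)$ lifts isometrically to $M$. Because of the funnel, the limit set is not the whole sphere. So the other end of $M$ is convex cocompact, and the group is totally degenerate. All but finitely many $\Sigma_k$ lie in the interior of $\CC$. We discard the others at the end of the proof, which only shifts the indices.

\emph{Verification.} The word $w^{(k)}$ does not use $P_n$, so consecutive blocks $z$ are glued to each other along $P_n$. This gives the diameter bound in (a).

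Each inserted solid torus lifts to a cover with cyclic fundamental group. That cover carries a unit vector field of divergence $2$, namely the gradient of a Busemann function. So the volume of the solid torus is at most half the area of its boundary. Consequently $\vol(R_k)$ is bounded by a constant times the number of blocks meeting $R_k$, which is $\lesssim k^a$. This proves (a).

Let $B_k$ be the part of the $k$th truncated block $z$ above $\Sigma_k$. For (b), let $\tau$ increase from $k$ to $k+1$ across a collar of $\Sigma_k$ in $B_k$, and be constant on the rest of $R_k$.

If $B$ and $B'$ are adjacent truncated blocks, or halves of blocks $z$, the Poincar\'e inequality gives $|f_B-f_{B'}|^2\lesssim\int_{B\cup B'}|\nabla f|^2$. This proves the first inequality of (c). For the second, let $\nu_k$ be the mean of the normalized volume measures of the $m_0$ truncated blocks $\alpha_1$ of $w^{(k)}$. Its density is $\lesssim k^{-a}$.

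In a copy of $w_j$, consecutive letters $\alpha_j$ are glued along $P_j$, because $w_{j-1}$ does not use $P_j$. If $j\geq2$, each letter $\alpha_j$ is also glued along $P_{j-1}$ to the first letter of the following copy of $w_{j-1}$. These adjacencies form a tree of bounded degree, whose root is adjacent to $B_k$. Send a unit flow through this tree from the root, delivering mass $1/m_0$ to each letter $\alpha_1$. Each copy of $w_j$ contributes at most $2L_j$ edges of the two types just described, and each of these carries flow at most $1/m_j$. The sum of the squares of the flow is therefore at most
\[
\sum_{j=1}^{n-1}\frac{2L_j}{m_j}=2(n-1)L\lesssim k^b .
\]
The difference between $\int f\,d\nu_k$ and the average of $f$ over the root is the sum over the edges of the flow times $f_{B'}-f_B$. The Cauchy--Schwarz inequality gives the second inequality of (c).
\end{proof}

\end{document}
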